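\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ls}{\lesssim}
\newcommand{\ep}{\epsilon}
\newcommand{\lam}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\rd}{\partial}
\newcommand{\nab}{\nabla}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\bv}{\langle v\rangle}
\newcommand{\fin}{f_{\mathrm{in}}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sH}{\mathsf H}
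\newcommand{\sK}{\mathsf K}
\newcommand{\sN}{\mathsf N}
\newcommand{\sI}{\mathsf I}

\begin{document}
\title[Stability thresholds for Vlasov--Poisson--Landau]{Stability thresholds for the Vlasov--Poisson--Landau system at every velocity regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Vlasov--Poisson--Landau system on $\T^3$ with collision frequency $\nu\ll1$, for perturbations of the global Maxwellian in a Gaussian weighted space $H^2_xH^s_v$. We prove global stability, enhanced dissipation and Landau damping for perturbations of size $\ep\nu^{1/2-s/3}$ when $0\le s<\frac12$, and of size $\ep\nu^{1/3}|\log\nu|^{1/2}$ when $s>\frac12$. We show that the first threshold is optimal. The nonzero spatial modes decay like $\exp(-\delta(\nu^{1/3}t)^{2/3})$.

This improves the theorem of Chaturvedi, Luk and Nguyen, which requires size $\ep\nu^{1/3}$ and eleven derivatives, and gives the rate $\exp(-\delta(\nu^{1/3}t)^{1/3})$. The proof rests on an $L^2$ estimate for the linearized system in the presence of a rough drift, and on an explicit corrector for the plasma echoes.
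\end{abstract}
\maketitle

\section{Introduction}

We consider the \textbf{Vlasov--Poisson--Landau system} for $F:[0,\infty)\times\T^3\times\R^3\to\R$, where $\T^3=\R^3/(2\pi\Z)^3$:
\begin{equation}\label{VPL}
\rd_tF+v\cdot\nab_xF+E\cdot\nab_vF=\nu Q(F,F),\qquad E=\nab_x\Delta_x^{-1}\Big(\int_{\R^3}F\,dv\Big)_{\neq}.
\end{equation}
The subscript $\neq$ means that the $x$-average has been removed. The \textbf{Landau operator} with Coulomb potential is
\[
Q(G,F)=\nab_v\cdot\big[(\Phi*G)\nab_vF-(\Phi*\nab_vG)F\big],\qquad \Phi(z)=\frac1{|z|}\Big(I-\frac{z\otimes z}{|z|^2}\Big).
\]
We are interested in the \textbf{weakly collisional regime} $\nu\ll1$.

Guo \cite{G12} proved that the Maxwellian $\mu=e^{-|v|^2}$ is asymptotically stable for each fixed $\nu>0$. The \emph{threshold problem} asks how large, in terms of $\nu$ and of the norm, the perturbation $f=(F-\mu)/\sqrt\mu$ may be. The reference result in finite regularity is the following.

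\begin{theorem}[Chaturvedi--Luk--Nguyen \cite{CLN}]\label{t.CLN}
Data of size $\ep_0\nu^{1/3}$ in a Gaussian weighted $H^{11}_{x,v}$ space lead to global solutions that converge to $\mu$. They exhibit Landau damping uniformly in $\nu$, and $f_{\neq}$ decays at the rate $\min\{e^{-\delta(\nu^{1/3}t)^{1/3}},e^{-\delta(\nu t)^{2/3}}\}$.
\end{theorem}

It is asked in \cite{CLN} whether data of size $\nu^{1/2}$ can be handled in a space of low regularity. We answer this question, and we find how the threshold passes from $\nu^{1/2}$ to $\nu^{1/3}$ as the regularity increases. Set
\begin{equation}\label{Theta}
\Theta_s(\nu)=\begin{cases}\nu^{\frac12-\frac s3}&\text{if }0\le s<\frac12,\\ \nu^{\frac13}|\log\nu|^{-\frac12}&\text{if }s=\frac12,\\ \nu^{\frac13}|\log\nu|^{\frac12}&\text{if }s>\frac12.\end{cases}
\end{equation}

\begin{theorem}\label{t.intro}
Data of size $\ep_0\Theta_s(\nu)$ in a Gaussian weighted $H^2_xH^s_v$ space lead to global solutions that converge to $\mu$. They exhibit Landau damping uniformly in $\nu$, and $f_{\neq}$ decays at the rate $e^{-\delta(\nu^{1/3}t)^{2/3}}$. For $0\le s<\frac12$ the size $\Theta_s(\nu)$ is optimal.
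\end{theorem}

The precise statements, including the meaning of optimality, are Theorems~\ref{t.main} and~\ref{t.sharp}. Compared with Theorem~\ref{t.CLN}, two derivatives in $x$ and just over half a derivative in $v$ suffice, the data may be larger than $\nu^{1/3}$ by an unbounded factor, and the exponent in the enhanced dissipation is doubled.

\subsection{Idea of the proof}

\subsubsection{A linear estimate with a drift}
Let $\lam=\nu^{1/3}$. The core of the paper is an $L^2_{x,v}$ estimate for the linearized system in which the transport term $E\cdot\nab_v$ is kept on the left-hand side. It uses no derivatives of the data, and it tolerates a field $E=E'+E''$ with
\[
\|E'\|_{L^1_tH^3_x}\ls\lam,\qquad \|E''\|_{L^2_tH^{3/2}_x}\ll\nu^{1/2}.
\]
Enhanced dissipation and Landau damping each come from a bounded Fourier multiplier. The multipliers are cut off at the velocity frequency $|k|/\lam$. This makes their commutators with both parts of the drift bounded, even though $H^{3/2}(\T^3)\not\subset L^\infty$.

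\subsubsection{Removing the linear evolution}
We write $f=g+h$, where $g$ is the linear evolution of the velocity frequencies below $1/\lam$. The field of $g$ plays the role of $E'$ up to time $1/\lam$. The remainder $h$ stays below $\nu^{1/2}$, so its field can play the role of $E''$.

\subsubsection{The echo corrector}
One interaction, $tE\cdot\nab_xg$, is too large to be treated as a source. We remove it with an explicit corrector, whose size is governed by the $B^{1/2}_{2,1}$ norm of the data in $v$. This is why the threshold changes its form at $s=\frac12$. An echo needs some time before it affects the density, so the corrector enters through a Gr\"onwall inequality and need not be small. This gives the logarithmic gain.

\subsection{Related works}

\subsubsection{Weakly collisional plasmas}
Collisionless Landau damping is due to Mouhot--Villani \cite{MV}. The threshold $\nu^{1/3}$ was first obtained by Bedrossian \cite{B17} for Fokker--Planck collisions. For \eqref{VPL}, Bedrossian--Zhao--Zi \cite{BZZ} treat $\nu$-independent Gevrey data. They also extend Theorem~\ref{t.CLN} to homogeneous backgrounds at a $\nu$-independent distance from $\mu$, a case that we do not cover.

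The closest works are two papers of Zhao and Zi. In \cite{ZZ1} they prove the threshold $\nu^{1/2}$ in $H^{\log}_xL^2_v$ for \emph{linear Fokker--Planck} collisions, and they show that its exponent is optimal. This is the analogue of our case $s=0$. In \cite{ZZ2} they construct solutions of \eqref{VPL} with data of size $\nu^{1/3}|\log\nu|^p$ in $H^{s_0}$, for $s_0$ large and $p>s_0+\frac72$, whose transport profiles inflate in $H^{s_0-4}$. Thus the power $\frac13$ cannot be lowered for stability of the profile in high norms.

\subsubsection{Sources of the methods}
Splitting off an approximate solution, so that the error falls below the $\nu^{1/2}$ threshold, is the quasilinear strategy used by Wei--Zhang \cite{WZ} for the Couette flow. Bounded multipliers were used at the $\nu^{1/2}$ threshold by Bedrossian--Vicol--Wang \cite{BVW}. Our multiplier for the density is a truncation of the one that Jabin--Lin--Tadmor \cite{JLT} introduced for averaging lemmas.

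We also use the hierarchy of velocity weights from \cite{G12}, time-decreasing weights as in \cite{DYZ}, the velocity splitting of Strain--Guo \cite{SG}, and the vector field $\nab_v+t\nab_x$ as in \cite{CLN}. The thin homogeneous bump in our counterexample comes from Lin--Zeng \cite{LZ} and \cite{ZZ1}.

\subsection{Discussions}
For $s>\frac12$ our result is not known to be optimal. The strongest conceivable statement is that Sobolev data of $\nu$-independent size give global solutions that converge to $\mu$. This is not excluded by \cite{ZZ2}, and we neither prove nor disprove it. We also do not claim that the powers of $|\log\nu|$ in \eqref{Theta}, or the exponent $\frac23$, are the best possible.

\subsection{Outline of the paper}
Sections~\ref{s.not} and~\ref{s.state} contain the notation and the main theorems. Section~\ref{s.coll} treats the collision operator, and Section~\ref{s.lin} proves the linear estimate. The linear evolution and the corrector are studied in Section~\ref{s.corr}. The nonlinear estimates are closed in Section~\ref{s.nl}. The two theorems are proved in Sections~\ref{s.end} and~\ref{s.sharp}. Local existence is in the appendix.

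\section{Notation}\label{s.not}

\subsection{Reformulation in terms of $f$}
We write $u_k$ for the Fourier coefficients in $x$, so that $u_0$ is the average and $u_{\neq}=u-u_0$. A hat denotes the Fourier transform in $v$, with dual variable $\eta$. Put
\[
\rho[u]=\int u_{\neq}\sqrt\mu\,dv,\qquad \phi[u]=(-\Delta_x)^{-1}\rho[u],\qquad E[u]=-\nab_x\phi[u],
\]
\[
\Gamma(a,b)=\mu^{-1/2}Q(\sqrt\mu\, a,\sqrt\mu\, b),\qquad Lu=-\Gamma(\sqrt\mu,u)-\Gamma(u,\sqrt\mu),
\]
and $D=\nab_v-v$, $Y=D+t\nab_x$. For a given field $E(t,x)$, define the linear operator
\[
\cP_Eu=\rd_tu+v\cdot\nab_xu+E\cdot Du+\nu Lu-2E[u]\cdot v\sqrt\mu .
\]
With $F=\mu+\sqrt\mu f$, the system \eqref{VPL} becomes
\begin{equation}\label{eq.f}
\cP_{E}f=\nu\Gamma(f,f),\qquad E=E[f],\qquad f|_{t=0}=\fin.
\end{equation}
As in \cite{CLN}, we assume that the data have the mass, momentum and energy of $\mu$:
\begin{equation}\label{cons}
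\iint \fin\sqrt\mu=0,\qquad\iint \fin v\sqrt\mu=0,\qquad\iint \fin|v|^2\sqrt\mu+\int|E[\fin]|^2=0 .
\end{equation}
Let $\Pi$ be the $L^2_v$ projection onto $\mathrm{span}\{1,v_i,|v|^2\}\sqrt\mu$. The identities \eqref{cons} are conserved, so
\begin{equation}\label{Pi}
\|\Pi f_0(t)\|_{L^2}\ls\|E(t)\|_{L^2}^2 .
\end{equation}

\subsection{Notations}
\textbf{Parameters.} We set $\lam=\nu^{1/3}$ and $\theta=\nu^{1/4}$, so that $\lam^{3/2}=\theta^2=\nu^{1/2}$. For a small $\delta>0$ let
\[
\om(t)=\exp\big\{\delta\big((\lam t)^{2/3}-1\big)_+\big\},\qquad \vartheta(t)=\min\{\lam t,1\}.
\]
Note that $\om=1$ for $t\le1/\lam$, that $0\le\dot\om\le\delta\lam(\lam t)^{-1/3}\om\le\delta\lam\om$ for $t>1/\lam$, and that $\|\om^{-1}\|_{L^2_t}\le C_\delta\lam^{-1/2}$.

\textbf{Norms.} The norms of $L^2_v$ and $L^2_{x,v}$ are $|\cdot|_2$ and $\|\cdot\|$. With $\sigma=\Phi*\mu$ we have, by \cite[Lemma 3]{G02},
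\begin{equation}\label{sigma}
\begin{aligned}
|u|_\sigma^2&:=\int\sigma\nab_vu\cdot\nab_v\bar u+\bv^{-1}|u|^2\,dv\\
&\approx|\bv^{-3/2}\nab_vu|_2^2+|\bv^{-3/2}v\times\nab_vu|_2^2+|\bv^{-1/2}u|_2^2 .
\end{aligned}
\end{equation}
The dual norm is $|\cdot|_{\sigma^*}$. We write $\|\cdot\|_\sigma$ and $\|\cdot\|_{\sigma^*}$ for the $L^2_x$ norms of these, and $L^p_TX$ for $L^p([0,T];X)$. Unlabelled Sobolev spaces refer to $x$, with an $L^2_v$ norm understood when the function depends on $v$. We also use
\[
\|u\|_{H^2_\theta}=\|\jb{\theta\nab_x}^2u\|,\qquad \|E\|_{\cH}=\|\jb{\theta\nab_x}^2E\|_{H^{3/2}} .
\]

\textbf{Velocity weights.} These have the form
\begin{equation}\label{W}
W=\bv^\ell e^{p\bv^2-\kappa\bv},\qquad 0<p\le\tfrac18,\quad 0\le\ell\le4,\quad 0\le\kappa\le\tfrac p2 .
\end{equation}
Thus $W\ge e^{p\bv^2/2}$. Moreover $\nab_v\log W$ is a scalar multiple of $v$, with a factor of modulus at most $7$, and at most $\frac12$ for large $|v|$.

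Implicit constants never depend on $\nu$ or $T$, nor on the parameters $\ep$, $M$, $C_0$ introduced in Section~\ref{s.corr}.

\section{Statement of the main theorems}\label{s.state}

Fix $q\in(0,\frac18]$ and set
\[
\|u\|_*=\|e^{q\bv^2}u\|,\qquad \|u\|_{(s)}=\|e^{q\bv^2}u\|_{H^2_xH^s_v}.
\]
A \emph{solution} on $[0,T]$ is a real function $f$ that solves \eqref{eq.f} and satisfies $e^{p\bv^2}f\in C_TH^2_xL^2_v\cap L^2_TH^2_xH^1_v$ for every $p<q$.

\begin{theorem}\label{t.main}
Let $0\le s<1$. Let $r=s$ if $s\le\frac12$, and fix any $r\in[0,s)$ if $s>\frac12$. There exist $\ep_0,\nu_0,\delta,C>0$, depending only on $q,s,r$, such that the following holds. If $0<\nu\le\nu_0$, the data satisfy \eqref{cons}, and
\begin{equation}\label{small}
\|\fin\|_{(s)}\le\ep_0\Theta_s(\nu),
\end{equation}
then \eqref{eq.f} has a unique global solution, and it obeys the following estimates.
\begin{enumerate}
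\item (Energy decay) $\|f(t)\|\le C\|\fin\|_{(s)}e^{-\delta(\nu t)^{2/3}}$.
\item (Enhanced dissipation) $\|f_{\neq}(t)\|\le C\|\fin\|_{(s)}e^{-\delta(\nu^{1/3}t)^{2/3}}$.
\item (Landau damping) $\|\jb t^re^{\delta(\nu^{1/3}t)^{2/3}}\rho[f]\|_{L^2_tH^{1/2}}\le C\|\fin\|_{(s)}$.
\item (Persistence of the linear estimates) If $s\le\frac12$, or if $\|\fin\|_{(s)}\le\nu^{1/3}$, then $\|f(t)\|\le C\|\fin\|_*$ and
\[
\|e^{\delta(\nu^{1/3}t)^{2/3}}f_{\neq}\|_{L^\infty_tL^2}+\|e^{\delta(\nu^{1/3}t)^{2/3}}\rho[f]\|_{L^2_tH^{1/2}}\le C\|(\fin)_{\neq}\|_* .
\]
\end{enumerate}
For $s=0$, \eqref{small} may be weakened to $\|\fin\|_*\le\ep_0\nu^{1/2}$ and $\|\fin\|_{(0)}\le\ep_0$.
\end{theorem}

\begin{theorem}\label{t.sharp}
For every $A\ge1$ there exists $K$ such that, for all sufficiently small $\nu$, there are smooth data $\fin$ with the following properties. They satisfy \eqref{cons}, $\mu+\sqrt\mu\fin>0$, and
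\[
\|\fin\|_{(s)}\le K\nu^{\frac12-\frac s3}\qquad\text{for all }s\in[0,1],
\]
but no solution on $[0,T]$, $T=\nu^{-1/3}$, satisfies both
\begin{equation}\label{fail}
\|f\|_{L^\infty_TL^2}\le A\|\fin\|_*\quad\text{and}\quad\|f_{\neq}\|_{L^\infty_TL^2}+\|\rho[f]\|_{L^2_TL^2}\le A\|(\fin)_{\neq}\|_* .
\end{equation}
\end{theorem}

\begin{remark}[Optimality]
For $s<\frac12$, part (4) of Theorem~\ref{t.main} therefore fails on any ball whose radius exceeds $\Theta_s(\nu)$ by an unbounded factor. For $s=\frac12$ the power of $\nu$ is optimal.
\end{remark}

\begin{remark}[Smoother data]
For $s\ge1$, apply Theorem~\ref{t.main} with any exponent in $(\frac12,1)$. In particular the theorem covers the data of \cite[Theorem 3.1]{CLN}. For those data one can interpolate (2) with the derivative bounds of \cite{CLN}. At the cost of one derivative, their estimates for $f_{\neq}$ and $\rho$ then hold with the rate $e^{-\delta(\nu^{1/3}t)^{2/3}}$. We make no claim about high derivatives for our larger class of data.
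\end{remark}

\section{Landau collision operator}\label{s.coll}

We use the following coercivity estimate \cite[Lemma 2]{G12}: $L$ is symmetric, its kernel is the range of $\Pi$, and
\begin{equation}\label{coer}
\jb{Lu,u}\gtrsim|(I-\Pi)u|_\sigma^2 .
\end{equation}
The next bounds are variants of those in \cite{G02,SG}. We include the proof because our weights are different.

\begin{lemma}\label{l.coll}
Let $W$ be as in \eqref{W}, or $W=1$. Then
\begin{gather}
|W\Gamma(a,b)|_{\sigma^*}\ls|\mu^{1/4}a|_2|Wb|_\sigma,\qquad |WLu|_{\sigma^*}\ls|Wu|_\sigma,\label{Gam}\\
\mathrm{Re}\jb{Lu,W^2u}\ge c|Wu|_\sigma^2-C|\mu^{1/4}u|_2^2 .\label{Lw}
\end{gather}
\end{lemma}

\begin{proof}
Let $G=\sqrt\mu\,a$ and $n=\nab_v\log W$. Integration by parts gives
\begin{equation}\label{weak}
\jb{\Gamma(a,b),W\varphi}=-\int\big[(\Phi*G)(\nab_v-v-n)(Wb)-(\Phi*\nab_v G)Wb\big]\cdot(\nab_v+v+n)\bar\varphi\,dv .
\end{equation}
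We have $\xi\cdot\Phi(z)\xi=|z\times\xi|^2|z|^{-3}$. Applying the Cauchy--Schwarz inequality separately on $|z|\le\bv/4$ and on its complement, we get, for real $\xi$,
\[
\xi\cdot(\Phi*|G|)\xi\ls|\mu^{1/4}a|_2\bv^{-3}\big(|\xi|^2+|v\times\xi|^2\big).
\]
Since $n$ is parallel to $v$, this and \eqref{sigma} bound the first term in \eqref{weak}. Next, $|\nab\cdot\Phi(z)|=2|z|^{-2}$, so
\[
|\Phi*\nab_vG|\ls\bv^{-2}\|G\|_{L^1}+\bv^{-3}\big(|\cdot|^{-2}*(\jb\cdot^3|G|)\big).
\]
By the Hardy--Littlewood--Sobolev inequality, the last convolution is bounded in $L^6$ by $|\mu^{1/4}a|_2$. Since $\|\bv^{-3/2}Wb\|_{L^3_v}\ls|Wb|_\sigma$, this bounds the second term. We have proved the estimate for $\Gamma$, and the one for $L$ follows.

Finally, $\Phi*\nab_v\mu=-2\sigma v$ and $\nab_v\cdot(\sigma v)=4\pi\mu$. So \eqref{weak} gives, with $V=Wu$,
\[
-\mathrm{Re}\jb{\Gamma(\sqrt\mu,u),W^2u}=\int\sigma\nab_vV\cdot\nab_v\bar V+(\sigma v\cdot v-\sigma n\cdot n-4\pi\mu)|V|^2\,dv .
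\]
For large $|v|$ the last coefficient is at least $c\bv^{-1}$. The contribution of $\Gamma(u,\sqrt\mu)$ is $O(|\mu^{1/4}u|_2|V|_\sigma)$ by \eqref{Gam}. This proves \eqref{Lw}.
\end{proof}

\section{Linear energy and density estimates}\label{s.lin}

Given a weight $W$, whose parameter $\kappa$ may depend on time, define
\begin{align*}
\|u\|_X={}&\|Wu\|_{L^\infty_TL^2}+\nu^{1/2}\|Wu\|_{L^2_T\sigma}\\
&+\|\om u_{\neq}\|_{L^\infty_TL^2}+\nu^{1/2}\|\om u_{\neq}\|_{L^2_T\sigma}+\|\om\rho[u]\|_{L^2_TH^{1/2}} .
\end{align*}
For a source $S$, let $\|S\|_{\cS}$ be the infimum of
\begin{align*}
&\|\om WS_1\|_{L^1_TL^2}+\lam^{-1/2}\|\om WS_2\|_{L^2_TL^2}\\
&\qquad+\nu^{-1/2}\big(\|WS_3\|_{L^2_T\sigma^*}+\|\om (S_3)_{\neq}\|_{L^2_T\sigma^*}\big)+\|\om\mu^{-1/3}S_4\|_{L^2_TL^2_xH^2_v}
\end{align*}
over all decompositions $S=S_1+S_2+S_3+S_4$ in which $S_4$ has zero $x$-average. We call $S_i$ a source of \emph{type $i$}.

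\begin{proposition}\label{p.lin}
Fix $p\in(0,\frac18]$ and let $\delta$ be small in terms of $p$. There exists $\ep_1>0$ such that the following holds for all small $\nu$. Let $E=E'+E''$, where $E',E''$ are real fields with zero average, $E'=0$ for $t>1/\lam$, the function $b_1:=\lam^{-1}\|E'\|_{H^3}$ is integrable, and
\begin{equation}\label{drift}
\lam^{-1/2}\|\om E\|_{L^2_TL^\infty}+\nu^{-1/2}\|\om E''\|_{L^2_TH^{3/2}}\le\ep_1 .
\end{equation}
Let $W$ be as in \eqref{W} with $\kappa(t)=8\int_0^t\|E\|_{L^\infty}$. If $\cP_Eu=S$ and $\bv^2Wu\in C_TL^2\cap L^2_T\sigma$, then
\begin{equation}\label{lin}
\|u\|_X^2\ls\|Wu(0)\|^2+\|S\|_{\cS}^2+\nu\int_0^T\|\Pi u_0\|^2dt+(1+\|b_1\|_{L^1})\int_0^Tb_1\|Wu\|^2dt .
\end{equation}
If $u_0\equiv0$, it is enough that $\cP_Eu-S$ be independent of $x$.
\end{proposition}

\begin{proof}
We may take $u$ real. By \eqref{drift}, $\kappa\le C_\delta\ep_1\le p/2$. The identities below are justified by mollifying in $x$. If $u_0\equiv0$, every test function we use has zero average, which gives the last assertion.

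Choose radial cutoffs $\chi_R(v)$, $R=1,2,4,\dots$, supported where $\bv\approx R$, with $\sum\chi_R^2=1$ and $|\rd^a\chi_R|\ls R^{-|a|}$. Put $V_R=\chi_Ru$ and
\begin{align*}
\sA&=\|Wu\|_{L^\infty_TL^2}+\nu^{1/2}\|Wu\|_{L^2_T\sigma},\\
\sB&=\|u_0+\om u_{\neq}\|_{L^\infty_TL^2}+\nu^{1/2}\|u_0+\om u_{\neq}\|_{L^2_T\sigma},\\
\sH&=\lam^{1/2}\|\om\bv^{-1/2}u_{\neq}\|_{L^2_TL^2},\\
\sK^2&=\sum_RR^{-1}\|\om|\nab_x|^{1/2}\jb{\nab_v}^{-2}V_R\|^2_{L^2_TL^2}.
\end{align*}
Let $\sN=\sA+\sB+\sH+\sK$. Let $\sI$ be the right-hand side of \eqref{lin} plus $C_\delta(\|S\|_{\cS}+\ep_1\sN)\sN$. Until the last step, implicit constants do not depend on $\delta$.

We record three facts. First, if $\psi$ has zero $x$-average, then writing $\jb{\psi,u}=\sum_R\jb{\chi_R\psi,V_R}$ gives
\begin{equation}\label{Kdual}
\int_0^T\om^2|\jb{\psi,u}|\,dt\ls\sK\,\|\om|\nab_x|^{-1/2}\bv\psi\|_{L^2_TL^2_xH^2_v}.
\end{equation}
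In particular $\|\om\rho[u]\|_{L^2_TH^{1/2}}\ls\sK$, so $\|u\|_X\ls\sN$. Second, we split at $\bv=(\lam t)^{1/3}$ and use $W^2\ge e^{p\bv^2}$ on the outer region. For $\delta\le p/4$ this gives
\begin{equation}\label{omdot}
\int_0^T\om\dot\om\|u_{\neq}\|^2dt\ls\delta(\sH^2+\sA^2).
\end{equation}
Third, each pairing of $S$ with a test function in Steps 1--3 contributes at most $C_\delta\|S\|_{\cS}\sN$. Indeed, type 1 pairs with the $L^\infty_TL^2$ norms, type 3 with the $L^2_T\sigma$ norms, and type 4 with $\sK$ through \eqref{Kdual}. Type 2 pairs with $\sH$ when the test function carries the factor $\om^2$. Otherwise we use $\|WS_2\|_{L^1_TL^2}\le C_\delta\lam^{-1/2}\|\om WS_2\|_{L^2_TL^2}$.

\emph{Step 1: the weighted energy.} Test the equation with $W^2u$. The drift contributes at most $8\|E\|_{L^\infty}\|\bv^{1/2}Wu\|^2$, which is cancelled by the term containing $\dot\kappa$. The term $\jb{E[u]\cdot v\sqrt\mu,W^2u}$ contributes $O(\sK^2)$ by \eqref{Kdual}. Hence \eqref{Lw} gives
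\begin{equation}\label{stepA}
\sA^2\ls\sI+\sB^2+\sK^2 .
\end{equation}

\emph{Step 2: the unweighted energy.} Let $e=\|u_0\|^2+\om^2(\|u_{\neq}\|^2+2\|E[u]\|_{L^2}^2)$. The integrals of $Du$ and $Lu$ against $\sqrt\mu$ vanish. So the continuity equation cancels the linear field term, and
\begin{align*}
\tfrac12\dot e+\nu\jb{Lu_0,u_0}+\nu\om^2\jb{Lu_{\neq},u_{\neq}}
={}&\om\dot\om(\|u_{\neq}\|^2+2\|E[u]\|_{L^2}^2)-(\om^2-1)\jb{E\cdot\nab_vu_0,u_{\neq}}\\
&+\jb{S+(E\cdot v)u,u_0+\om^2u_{\neq}}+2\om^2\jb{S,\phi[u]\sqrt\mu}.
\end{align*}
Where $\om\neq1$ we have $E=E''$. Since $\|\nab_vu\|\ls\|Wu\|_\sigma$, the second term on the right contributes $O(\ep_1\sA\sB)$. By \eqref{drift}, the terms with $(E\cdot v)u$ contribute $O(C_\delta\ep_1\sA^2+\ep_1\sA\sH)$. Also $\nu\|\om\Pi u_{\neq}\|^2_{L^2_T\sigma}\ls\lam^2\sH^2$. Using \eqref{coer} and \eqref{omdot}, we obtain
\begin{equation}\label{stepB}
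\sB^2\ls\sI+(\delta+\lam^2)\sH^2+\delta\sA^2 .
\end{equation}

\emph{Step 3: the multipliers.} Let $\lam_R=\lam/R$. Let $m_R(k,\eta)$ be either of
\[
m_R^{H}=\frac{\lam_R\,k\cdot\eta}{|k|^2+\lam_R^2|\eta|^2},\qquad m_R^{K}=\frac1R\,\frac{k\cdot\eta}{\jb\eta(|k|+\lam\jb\eta)} .
\]
Both vanish at $k=0$. Direct differentiation gives
\begin{equation}\label{symb}
|m_R|+|\eta||\nab_\eta m_R|\ls1,\qquad|\nab_km_R|\ls(|k|+\lam_R|\eta|)^{-1},
\end{equation}
and, for $|k|\ge1$,
\begin{equation}\label{pos}
k\cdot\nab_\eta m_R^H\ge\lam_R-3\lam_R^3|\eta|^2,\qquad k\cdot\nab_\eta m_R^K\ge\frac{|k|}{2R\jb\eta^4}-\lam_R .
\end{equation}
Let $\cM=\sum_R\chi_Rm_R\chi_R$, where $m_R$ acts as a Fourier multiplier. Because of the supports, $\cM$ is bounded on $L^2$ with any power of $\bv$ as a weight. It is also bounded for $\|\cdot\|_\sigma$. This follows from \eqref{sigma}, since $v\times\nab_v$ commutes with $\chi_R$, and its commutator with $m_R$ has the bounded symbol $\pm\eta\times\nab_\eta m_R$. For the same reasons \eqref{Kdual} holds with $\cM u$ in place of $u$. The equation gives
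\begin{equation}\label{mult}
\begin{aligned}
\frac d{dt}\jb{\cM u,u}+\sum_R\jb{(k\cdot\nab_\eta m_R)V_R,V_R}
={}&-\sum_R\jb{[m_R,E\cdot\nab_v]V_R,V_R}+2\sum_R\jb{(E\cdot\nab_v\chi_R)u,m_RV_R}\\
&+2\jb{S+(E\cdot v)u-\nu Lu+2E[u]\cdot v\sqrt\mu,\cM u}.
\end{aligned}
\end{equation}
With $m_R=m^K_R$, and with the drift regarded as a source, this identity also shows that $\sK$ is finite.

We now bound the commutator. By Plancherel's theorem and symmetry, its $R$-th term is at most a constant times
\[
\int\sum_{|k|\ge|k'|,\ k\neq k'}|m_R(k,\eta)-m_R(k',\eta)|\,|E_{k-k'}|\,|\eta|\,|\hat V_{R,k'}|\,|\hat V_{R,k}|\,d\eta .
\]
For $E'$ we use $|\eta||m_R(k,\eta)-m_R(k',\eta)|\ls R\lam^{-1}|k-k'|$ and $\sum_l|l||E'_l|\ls\lam b_1$. The sum over $R$ is then $O(b_1\|Wu\|^2)$.

For $E''$ we use $|m_R(k,\eta)-m_R(k',\eta)|\ls|k-k'|/|k|$, which also follows from \eqref{symb}. Since $\sum_{0<|l|\le2|k|}|l|^{-1}\ls|k|^2$, any sequence $a\ge0$ satisfies
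\[
\sum_{k\neq0}\Big(\sum_{0<|l|\le2|k|}\frac{|l|}{|k|}|E''_l|a_{k-l}\Big)^2\ls\sum_{k,l}|l|^3|E''_l|^2a_{k-l}^2\ls\|E''\|_{H^{3/2}}^2\|a\|_{\ell^2}^2 .
\]
So this part of the commutator is $O(\|E''\|_{H^{3/2}}\|Wu\|_\sigma\|u_{\neq}\|)$.

Multiply \eqref{mult} by $\om^2$ and integrate in time. The commutator contributes $O(\sI)$, because $\om=1$ on the support of $E'$. The terms with $E\cdot\nab_v\chi_R$ and $(E\cdot v)u$ contribute $O(\ep_1\sA\sH)$. The boundary terms and the term with $L$ contribute $O(\sB^2)$. The term with $\dot\om$ is bounded by \eqref{omdot}. The negative parts in \eqref{pos} contribute $O(\sB^2)$ for $m^H_R$, since $\lam_R^3=\nu R^{-3}$, and $O(\sH^2)$ for $m^K_R$.

It remains to bound the term with $E[u]$. For $m^K_R$ we use \eqref{Kdual}. For $m^H_R$ we gain a factor $\lam$, because $|m^H_R|\le\lam|\eta|$ and the extra derivative can be put on $\chi_Rv\sqrt\mu$. We conclude that
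\begin{align}
\sH^2&\ls\sI+\sB^2+\delta(\sH^2+\sA^2)+\lam\sK^2,\label{stepH}\\
\sK^2&\ls\sI+\sB^2+\sH^2+\delta\sA^2+\|\om E[u]\|^2_{L^2_TH^{-1/2}}.\label{stepK}
\end{align}
The modes $|k|>k_0$ contribute $O(k_0^{-4}\sK^2)$ to the last term. We fix $k_0$ so large that this is absorbed.

\emph{Step 4: the low modes of the density.} Let $0<|k|\le k_0$, $y=\om u_k$ and $\varrho=\om\rho[u]_k$. Then
\[
(\rd_t+\lam+ik\cdot v)y=-2i|k|^{-2}\varrho\,k\cdot v\sqrt\mu+G,\qquad G=(\lam\om+\dot\om)u_k+\om(S-\nu Lu-E\cdot Du)_k .
\]
Duhamel's formula gives the Volterra equation
\[
\varrho(t)+\int_0^te^{-\lam(t-\tau)}(t-\tau)\hat\mu(k(t-\tau))\varrho(\tau)\,d\tau=\mathfrak n(t),
\]
where $\mathfrak n$ is the density generated by $y(0)$ and $G$ under $\rd_t+\lam+ik\cdot v$. The Maxwellian satisfies the Penrose condition \cite{MV}:
\[
\inf_{k\neq0}\ \inf_{\mathrm{Re}\,z\ge0}\Big|1+\int_0^\infty e^{-zt}t\hat\mu(kt)\,dt\Big|>0 .
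\]
By Plancherel's theorem and causality, $\|\varrho\|_{L^2_T}\ls\|\mathfrak n\|_{L^2_T}$. For $\|\zeta\|_{L^2_T}=1$ we have
\[
\int_0^T\mathfrak n\zeta\,dt=\int\Psi(0)y(0)\,dv+\int_0^T\!\!\int\Psi G\,dv\,d\tau,\qquad\Psi(\tau)=\sqrt\mu\int_\tau^Te^{-(\lam+ik\cdot v)(t-\tau)}\zeta(t)\,dt .
\]
Plancherel's theorem in the variable $k\cdot v$ gives
\[
|\bv\Psi(\tau)|_2^2+\lam^2|\nab_v\Psi(\tau)|_2^2\ls\int_\tau^Te^{-\lam(t-\tau)}|\zeta(t)|^2dt .
\]
The right-hand side is at most $1$, and its integral in $\tau$ is at most $1/\lam$. In particular $\nu\int_0^T|\Psi|_\sigma^2\ls1$.

Therefore the first term of $G$ contributes $O(\sH)$, the term with $L$ contributes $O(\sB)$, and the term with $E''$ contributes $O(\ep_1\sA)$. After an integration by parts in $v$, the term with $E'$ contributes $O(\int_0^T b_1\|u\|)$. Sources of types 1--3 contribute $O(\|S\|_{\cS})$. So does type 4, by Young's inequality in time, because the $v$-transform of $\sqrt\mu(S_4)_k$ is $O(\jb\eta^{-2}\|\mu^{-1/3}S_4\|_{L^2_xH^2_v})$. Hence $\|\varrho\|_{L^2_T}^2\ls\sI+\sB^2+\sH^2$, and \eqref{stepK} becomes
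\[
\sK^2\ls\sI+\sB^2+\sH^2+\delta\sA^2 .
\]

\emph{Step 5: conclusion.} For small $\delta$ and $\lam$, the last inequality, \eqref{stepH} and \eqref{stepA} give $\sA^2+\sH^2+\sK^2\ls\sI+\sB^2$. Then \eqref{stepB} gives $\sN^2\ls\sI$. Choosing $\ep_1$ small in terms of $\delta$ proves \eqref{lin}.
\end{proof}

\section{The linear evolution and the echo corrector}\label{s.corr}

From now on $\delta$ is so small that Proposition~\ref{p.lin} applies both with $(p,\delta)=(q/8,\delta)$ and with $(q/2,6\delta)$. Constants may depend on $\delta$.

\subsection{Decomposition of the data}
In this section and the next, we assume \eqref{cons} and that
\begin{equation}\label{dec}
e^{q\bv^2}\fin=\varphi_\infty+\sum_{1\le N\le1/\lam}\varphi_N .
\end{equation}
Here $N$ is dyadic, all the pieces are real, and $\varphi_N$ has Fourier support in $\{|k|\le1/\theta,\ |\eta|\le2N\}$. Put $c_N=\|\varphi_N\|_{H^2}$ and $c_{j,N}=|(\varphi_N)_j|_2$. We define $\ep$ and $M$ by
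\begin{equation}\label{epM}
\ep\nu^{1/2}=\lam\sum_NNc_N+\|\varphi_\infty\|_{H^2_\theta},\qquad M=\max\Big\{1,\ \lam^{-1}\sum_NN^{1/2}c_N\Big\}.
\end{equation}
In particular $\sum_Nc_N\le\min\{M\lam,\ep\lam^{1/2}\}$.

\subsection{The linear evolution}
Let $g_{j,N}$ solve $\cP_0g_{j,N}=0$ with data $e^{-q\bv^2}(\varphi_N)_je^{ij\cdot x}$. When $j=0$ we first apply $I-\Pi$ to these data. Put $g_N=\sum_jg_{j,N}$ and $g=\sum_Ng_N$. Then $g$ is real, it contains only modes $|j|\le1/\theta$, and $\Pi g_0\equiv0$.

Let $X_*$ be the norm $X$ with $T=\infty$, $W=e^{q\bv^2/2}$, and $\om^6$ in place of $\om$.

\begin{lemma}\label{l.g}
For $|a|\le2$ we have $\|Y^ag_{j,N}\|_{X_*}\ls N^{|a|}c_{j,N}$.
\end{lemma}

\begin{proof}
The operator $Y$ commutes with $\rd_t+v\cdot\nab_x$. Since $Q$ is translation invariant, $Y\Gamma(u,u')=\Gamma(Yu,u')+\Gamma(u,Yu')$. Moreover $E[Y^au]=(t\nab_x)^aE[u]$. So, writing $u=g_{j,N}$ and $\psi_c=D^c\sqrt\mu$,
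\[
\cP_0Y^au=\sum_{b<a}\binom ab\Big(\nu\Gamma(\psi_{a-b},Y^bu)+\nu\Gamma(Y^bu,\psi_{a-b})+2E[Y^bu]\cdot D^{a-b}(v\sqrt\mu)\Big).
\]
The first two terms are of type 3, by \eqref{Gam}, and the last is of type 4. Their norms are bounded by $\sum_{b<a}\|Y^bu\|_{X_*}$. Also $\Pi u_0=0$, and $\|\Pi(Y^au)_0\|\ls\|u\|_\sigma$. The claim follows from Proposition~\ref{p.lin} by induction on $|a|$.
\end{proof}

We list the consequences. By orthogonality in $j$,
\begin{equation}\label{g1}
\sum_{|\alpha|\le2}\|\rd_x^\alpha g\|_{X_*}\ls\sum_Nc_N,\qquad\sum_{|\alpha|\le2}\|\rd_x^\alpha Yg\|_{X_*}\ls\ep\lam^{1/2},
\end{equation}
and
\begin{equation}\label{g2}
\|\om\jb{t/N}E[g_N]\|_{L^2_tH^{7/2}}\ls c_N .
\end{equation}
Since $\|\jb{t/N}^{-1}\|_{L^2_t}\ls N^{1/2}$, summation over $N$ gives
\begin{equation}\label{g3}
\|\om E[g]\|_{(L^1_t\cap L^2_t)H^{7/2}}\ls M\lam,\qquad\|\om\jb tE[g]\|_{L^2_tH^{7/2}}\ls\ep\lam^{1/2}.
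\end{equation}
Finally, write $g_{j,N}=e^{ij\cdot(x-tv)}\tilde g_{j,N}(t,v)$, so that $Y$ acts on $\tilde g_{j,N}$ as $D$. Let $W_*=e^{q\bv^2/4}$. H\"older's inequality between the weighted part and the decaying part of the $X_*$ norm gives
\begin{equation}\label{g4}
|\rd_v^a(W_*\tilde g_{j,N})(t)|_2\ls\om(t)^{-2}N^{|a|}c_{j,N}\qquad(j\neq0,\ |a|\le2).
\end{equation}

\subsection{The corrector}
Let $b_2(t)=\lam\jb{\lam t}^{-2}$.

\begin{lemma}\label{l.U}
Let $\cE(t,x)$ be a field with zero average, and let $U$ solve
\begin{equation}\label{Udef}
(\rd_t+\lam+v\cdot\nab_x)U=t\,\cE\cdot\nab_xg,\qquad U(0)=0 .
\end{equation}
Then
\begin{gather}
\|\jb{\nab_x}W_*U(t)\|_{H^2_\theta}+\lam\|\nab_v(W_*U)(t)\|_{H^2_\theta}\ls\frac{M}{\om(t)\jb{\lam t}}\|\vartheta\cE\|_{L^2([0,t];\cH)},\label{U1}\\
\|\om E[U]\|_{L^2_T\cH}\ls M\|\vartheta\cE\|_{L^2_T\cH},\label{U2}\\
\|\om E[U]\|^2_{L^2_T\cH}\ls\ep^2\|\cE\|^2_{L^2_T\cH}+M^2\int_0^Tb_2(t)\|\cE\|^2_{L^2([0,t];\cH)}\,dt .\label{U3}
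\end{gather}
\end{lemma}

\begin{proof}
The coefficient $U_k$ is the sum, over $N$ and over $j+l=k$ with $j,l\neq0$, of
\[
U_{jlN}(t)=\int_0^te^{-\lam(t-\tau)}\,i\tau j\cdot\cE_l(\tau)\,e^{-i\zeta\cdot v}\,\tilde g_{j,N}(\tau)\,d\tau,\qquad\zeta=kt-l\tau=k(t-\tau)+j\tau .
\]
All sums will be carried out with the inequality
\begin{equation}\label{conv}
\Big\|\jb{\theta k}^2\sum_{j+l=k}\frac{|j|(|j|+|l|)}{|l|^{1/2}}c_{j,N}e_l\Big\|_{\ell^2_k}\ls c_N\big\|\jb{\theta l}^2|l|^{3/2}e_l\big\|_{\ell^2_l},
\end{equation}
valid for any $e_l\ge0$. To prove it, note that $\jb{\theta k}\ls\jb{\theta l}$, because $|j|\le1/\theta$. After factoring out $|j|^2c_{j,N}$ and $\jb{\theta l}^2|l|^{3/2}e_l$, the remaining kernel is $O(|j|^{-2}+|l|^{-2})$. Since $|\cdot|^{-2}\in\ell^2(\Z^3\setminus\{0\})$, Young's inequality applies.

\emph{Proof of \eqref{U1}.} For $l\neq0$ and any $\xi\in\R^3$,
\begin{equation}\label{line}
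\int_\R\jb{(\xi-l\tau)/N}^{-2}d\tau\le\pi N/|l| .
\end{equation}
Taking the Fourier transform in $v$ and using the Cauchy--Schwarz inequality in $\tau$, we deduce that
\[
\Big|\int_0^ta(\tau)e^{i\tau l\cdot v}G(\tau)\,d\tau\Big|_2^2\ls\frac N{|l|}\int_0^t|a|^2\big(|G|_2^2+N^{-2}|\nab_vG|_2^2\big)d\tau .
\]
We apply this with $G=W_*\tilde g_{j,N}$ and with $G=\nab_v(W_*\tilde g_{j,N})$, and we use \eqref{g4}. The operators $\jb{\nab_x}$ and $\lam\nab_v$ cost a factor
\[
\jb k+\lam|\zeta|+\lam N\ls(|j|+|l|)\jb{\lam(t-\tau)}\jb{\lam\tau}.
\]
Since $\om(t)\le\om(\tau)e^{\lam(t-\tau)/2}$, we also have
\begin{equation}\label{time}
e^{-\lam(t-\tau)}\jb{\lam(t-\tau)}\jb{\lam\tau}\,\tau\,\om(\tau)^{-2}\ls\frac{\vartheta(\tau)}{\lam\,\om(t)\jb{\lam t}} .
\end{equation}
Therefore
\[
\jb k|W_*U_{jlN}|_2+\lam|\nab_v(W_*U_{jlN})|_2\ls\frac{N^{1/2}}{\lam\,\om(t)\jb{\lam t}}\,\frac{|j|(|j|+|l|)}{|l|^{1/2}}\,c_{j,N}\|\vartheta\cE_l\|_{L^2(0,t)} .
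\]
Now \eqref{conv} and \eqref{epM} give \eqref{U1}.

\emph{Proof of \eqref{U2} and \eqref{U3}.} Let $k\neq0$. Let $\rho_{jlN}=\int U_{jlN}\sqrt\mu\,dv$, and let $\hat G(\tau,\cdot)$ be the $v$-transform of $\sqrt\mu\,\tilde g_{j,N}(\tau)$. The trace theorem on lines and \eqref{g4} give, for fixed $\tau$,
\[
\int_\R\jb{\zeta/N}^4|\hat G(\tau,\zeta)|^2dt\ls|k|^{-1}\om(\tau)^{-4}c_{j,N}^2 .
\]
We use the Cauchy--Schwarz inequality in $\tau$ with \eqref{line}, and then integrate in $t$. This yields
\[
\|\om\rho_{jlN}\|_{L^2_T}^2\ls\frac{Nc_{j,N}^2}{|k||l|}\int_0^TJ(\tau)|\cE_l(\tau)|^2d\tau,\qquad J(\tau)=\sup_{\tau\le t\le T}\frac{\om(t)^2e^{-2\lam(t-\tau)}\tau^2|j|^2}{\om(\tau)^4\jb{\zeta/N}^2}.
\]
By \eqref{time}, $J(\tau)\ls\lam^{-2}|j|^2\vartheta(\tau)^2$. Together with \eqref{conv}, this proves \eqref{U2}.

Alternatively, we can use $\tau|j|\le|\zeta|+|k|(t-\tau)$, which gives
\[
J(\tau)\ls N^2+\frac{|k|^2}{\lam^2}\,\frac{\min\{\lam(T-\tau),1\}}{\om(\tau)^2}\ls N^2+\frac{|k|^2}{\lam^2}\int_\tau^Tb_2(t)\,dt .
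\]
We have $\sum_NN^{3/2}c_N\le\lam^{-1/2}\sum_NNc_N\le\ep$. So Fubini's theorem and \eqref{conv} prove \eqref{U3}.
\end{proof}

\section{Nonlinear energy estimates}\label{s.nl}

Let $p=q/8$, $E=E[f]$ and $\kappa(t)=8\int_0^t\|E\|_{L^\infty}$. Define
\[
W_n=\bv^{4-2n}e^{p\bv^2-\kappa\bv},\qquad\|u\|_{\mathbb X}=\sum_{|\alpha|\le2}\theta^{|\alpha|}\|\rd_x^\alpha u\|_{X(W_{|\alpha|})},
\]
where $X(W)$ is the norm $X$ with weight $W$. Note that $\bv^2W_n\ls W_*$.

\begin{proposition}\label{p.nl}
There exist constants $C_0,C_1$ such that the following holds for all small $\nu$. If $M\le|\log\nu|$ and $\ep\le e^{-C_0M^2}$, then the solution is global, and $h=f-g$ satisfies, with $T=\infty$,
\begin{equation}\label{hbound}
\|h\|_{\mathbb X}\le e^{C_1M^2}\ep\nu^{1/2}.
\end{equation}
Moreover,
\begin{equation}\label{persist}
\|f\|_{X(W_2)}\le e^{C_1M^2}\|\fin\|_*,\qquad\|f_{\neq}\|_{X(W_2)}\le e^{C_1M^2}\|(\fin)_{\neq}\|_* .
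\end{equation}
\end{proposition}

\begin{proof}
We may assume $\ep>0$. We have
\[
h(0)=e^{-q\bv^2}\varphi_\infty+\Pi\big(\fin-e^{-q\bv^2}\varphi_\infty\big)_0 .
\]
By \eqref{Pi} and \eqref{epM},
\begin{equation}\label{h0}
\|W_*h(0)\|_{H^2_\theta}\ls\ep\nu^{1/2}+\|\fin\|^2\ls M\ep\nu^{1/2}.
\end{equation}
We start from the local solution of Lemma~\ref{l.loc} and make the \textbf{bootstrap assumption}
\begin{equation}\label{boot}
\|h\|_{\mathbb X}\le\ep^{1/2}\nu^{1/2}\quad\text{on }[0,T].
\end{equation}

\emph{Step 1: consequences of the bootstrap assumption.} Set
\[
E'=E[g]\mathbf 1_{t\le1/\lam},\qquad E''=E-E',\qquad\cF(t)=\|\om E[h]\|_{L^2([0,t];\cH)} .
\]
We have $\cF(T)\ls\|h\|_{\mathbb X}$ and $\|E[h]\|_{L^\infty}\ls\theta^{-1/2}\|E[h]\|_{\cH}$. So \eqref{g3} gives
\begin{equation}\label{fields}
\lam^{-1/2}\|\om E\|_{L^2_TL^\infty}+\nu^{-1/2}\|\om E''\|_{L^2_T\cH}\ls\ep^{1/2},\qquad\|b_1\|_{L^1}\ls M .
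\end{equation}
Thus Proposition~\ref{p.lin} applies. Since $\theta^2=\nu^{1/2}$, \eqref{g1} and \eqref{boot} also give
\begin{equation}\label{fsmall}
\sum_{|\alpha|\le2}\|\rd_x^\alpha f\|_{X(W_2)}\ls\ep^{1/2}.
\end{equation}
By Lemma~\ref{l.loc}, the solution can be continued as long as \eqref{boot} holds.

\emph{Step 2: subtracting the corrector.} We have
\[
\cP_Eh=\nu\Gamma(f,f)-E\cdot Yg+tE\cdot\nab_xg .
\]
Let $U$ solve \eqref{Udef} with $\cE=E$, and put $z=h-U$. Then $\cP_E\rd_x^\alpha z=\rd_x^\alpha S-[\rd_x^\alpha,E]\cdot Dz$, where
\[
S=\nu\Gamma(f,f)-E\cdot Yg+\lam U-\nu LU+2E[U]\cdot v\sqrt\mu-E\cdot DU .
\]
Define the nondecreasing function
\[
\Lambda(t)=\|z\|_{\mathbb X([0,t])}+\cF(t)+\ep\nu^{1/2},
\]
and write $\Lambda=\Lambda(T)$. By \eqref{g3} and the monotonicity of $\vartheta$,
\begin{equation}\label{thetaE}
\|\vartheta E\|_{L^2([0,t];\cH)}\ls\ep\nu^{1/2}+\vartheta(t)\cF(t).
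\end{equation}
Hence \eqref{U1} and \eqref{U2} give $\|U\|_{\mathbb X}\ls M\Lambda$, and so $\|h\|_{\mathbb X}\ls M\Lambda$. Applying \eqref{U2} to $E[g]$ and \eqref{U3} to $E[h]$, we also get
\begin{equation}\label{EU}
\|\om E[U]\|^2_{L^2_T\cH}\ls M^2\ep^2\nu+\ep^2\Lambda^2+M^2\int_0^Tb_2\Lambda(t)^2dt .
\end{equation}

\emph{Step 3: the sources.} For each term we bound the $\cS$ norm of $\theta^{|\alpha|}\rd_x^\alpha$ of that term, with the weight $W_{|\alpha|}$, for $|\alpha|\le2$. We repeatedly use the product estimate $\|ab\|_{H^n}\ls\|a\|_{H^2}\|b\|_{H^n}$ for $n=0,1,2$. It follows from the Leibniz rule and the Sobolev inequalities, and so it applies to any bounded bilinear map acting pointwise in $x$.

\begin{enumerate}
\item Write $\Gamma(f,f)=\Gamma(f,h)+\Gamma(h,g)+\Gamma(g,g)$, and note that $\Gamma(a,b)_{\neq}=\Gamma(a_{\neq},b)_{\neq}+\Gamma(a_0,b_{\neq})$. By \eqref{Gam}, \eqref{g1} and \eqref{fsmall}, $\nu\Gamma(f,f)$ is of type 3, with norm
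\[
\ls\ep^{1/2}\|h\|_{\mathbb X}+\Big(\sum_Nc_N\Big)^2\ls\ep^{1/2}M\Lambda+M\ep\nu^{1/2}.
\]

\item By \eqref{g1} and \eqref{g3}, $E[g]\cdot Yg$ is of type 1, with norm $\ls M\lam\cdot\ep\lam^{1/2}=M\ep\nu^{1/2}$. The term $E[h]\cdot Yg$ is of type 2, with norm $\ls\ep\cF(T)$.

\item The terms $\lam U$ and $\nu LU$ are of types 2 and 3. By \eqref{U1} and \eqref{thetaE}, their squared norms are $\ls M^2\int_0^Tb_2\Lambda(t)^2dt$.

\item The term $E[U]\cdot v\sqrt\mu$ is of type 4, and it is bounded by \eqref{EU}.

\item The term $E''\cdot DU=D\cdot(E''U)$ is of type 3. Since $H^1\cdot H^1\subset L^2$, \eqref{fields} and \eqref{U1} bound its norm by a constant times
\[
\nu^{-1/2}\|\om E''\|_{L^2_T\cH}\,\|\jb{\nab_x}W_*U\|_{L^\infty_TH^2_\theta}\ls\ep^{1/2}M\Lambda .
\]

\item The term $E'\cdot DU$ is of type 1. By \eqref{g3}, $\int b_1\vartheta\,dt\le\int_0^{1/\lam}t\|E[g]\|_{H^3}dt\ls\ep$. So \eqref{U1} and \eqref{thetaE} bound its norm by a constant times
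\[
M\int_0^Tb_1\big(\ep\nu^{1/2}+\vartheta\cF\big)dt\ls M^2\ep\nu^{1/2}+M\ep\Lambda .
\]

\item The commutator $\theta^{|\alpha|}[\rd_x^\alpha,E]\cdot Dz$ is of type 1. It contains only derivatives of $z$ of order $m<n=|\alpha|$, and $|W_nDu|_2\ls|W_mu|_\sigma$. For $E[h]$ we use
\[
\theta\|\nab_x\cE\|_{L^\infty}+\theta^{3/2}\|\nab_x^2\cE\|_{L^6}\ls\|\cE\|_{\cH},\qquad\theta^{1/2}\|u\|_{L^3_xL^2_v}\ls\|u\|+\theta\|\nab_xu\| .
\]
For $E[g]$ we use its $H^3$ norm, which comes with a spare factor $\theta$. The resulting bound is
\[
\ls\nu^{-1/2}\big(\cF(T)+\theta M\lam\big)\|z\|_{\mathbb X}\ls(\ep^{1/2}+M\nu^{1/12})\Lambda .
\]
\end{enumerate}

Finally, $\Pi z_0=\Pi f_0-\Pi U_0$. By \eqref{Pi}, \eqref{fsmall}, \eqref{g3} and \eqref{U1},
\[
\nu\int_0^T\|\Pi z_0\|^2dt\ls\ep^2\nu+\nu\Lambda^2+M^2\int_0^Tb_2\Lambda(t)^2dt .
\]

\emph{Step 4: closing the estimate.} Apply Proposition~\ref{p.lin} to each $\theta^{|\alpha|}\rd_x^\alpha z$. Use \eqref{h0}, and bound $\cF(T)\ls\|z\|_{\mathbb X}+\|\om E[U]\|_{L^2_T\cH}$ by means of \eqref{EU}. We obtain
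\[
\Lambda(T)^2\ls M^4\ep^2\nu+M^2(\ep+\nu^{1/6})\Lambda(T)^2+\int_0^T(Mb_1+M^2b_2)\Lambda(t)^2dt .
\]
The same inequality holds at every earlier time. The middle term is absorbed when $C_0$ is large and $\nu$ is small. Since $\int(Mb_1+M^2b_2)\,dt\ls M^2$, Gr\"onwall's inequality gives \eqref{hbound}, with $C_1$ independent of $C_0$. For $C_0>2C_1$ this improves \eqref{boot}. Hence the solution is global.

\emph{Step 5: proof of \eqref{persist}.} Apply Proposition~\ref{p.lin} to $f$, with the weight $W_2$. By \eqref{Gam} and \eqref{fsmall}, the source $\nu\Gamma(f,f)$ has norm $\ls\ep^{1/2}\|f\|_X$. By \eqref{Pi}, $\nu\int\|\Pi f_0\|^2\ls\nu\|f\|_X^2$. Gr\"onwall's inequality gives the first bound.

Next, up to a function independent of $x$,
\[
\cP_Ef_{\neq}=-E\cdot Dh_0-E\cdot(Yg)_0+\nu\Gamma(f,f_{\neq})+\nu\Gamma(f_{\neq},f_0).
\]
These terms are of types 1, 2, 3 and 3. Since $E=E[f_{\neq}]$, each has norm $\ls\ep^{1/2}\|f_{\neq}\|_X$, by \eqref{boot}, \eqref{g1} and \eqref{fsmall}. The last assertion of Proposition~\ref{p.lin} and Gr\"onwall's inequality give the second bound, after increasing $C_1$.
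\end{proof}

\section{Putting everything together}\label{s.end}

\begin{proof}[Proof of Theorem~\ref{t.main}]
\emph{The hypotheses of Proposition~\ref{p.nl}.} For $s=0$ take $\varphi_\infty=e^{q\bv^2}\fin$. Then $g=0$, $M=1$, and
\[
\ep\ls\nu^{-1/2}\|\fin\|_*+\|\fin\|_{(0)}\ls\ep_0 .
\]
For $s>0$ let $\varphi_N$ be the Littlewood--Paley pieces in $v$ of $e^{q\bv^2}\fin$, restricted to $|k|\le1/\theta$. Then $\sum_NN^{2s}c_N^2\ls\|\fin\|_{(s)}^2$, and
\[
\ep\nu^{1/2}\ls\lam^s\|\fin\|_{(s)},\qquad\sum_NN^{1/2}c_N\ls\|\fin\|_{(s)}\times\begin{cases}\lam^{s-1/2}&\text{if }s<\frac12,\\|\log\nu|^{1/2}&\text{if }s=\frac12,\\1&\text{if }s>\frac12.\end{cases}
\]
If $s\le\frac12$, then \eqref{small} gives $M=1$ and $\ep\ls\ep_0$. If $s>\frac12$, it gives
\[
M^2\le1+C\ep_0^2|\log\nu|,\qquad\ep\ls\lam^{s-1/2}|\log\nu|^{1/2}.
\]
In all cases Proposition~\ref{p.nl} applies when $\ep_0$ and $\nu_0$ are small. After decreasing $\ep_0$, it yields
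\begin{equation}\label{hfinal}
\|h\|_{\mathbb X}\ls\lam^r\|\fin\|_{(s)}.
\end{equation}

\emph{Parts (2)--(4).} By \eqref{g1} and \eqref{hfinal}, $\mathsf a:=\|f\|_{X(W_2)}\ls\|\fin\|_{(s)}$. This gives (2). Under the hypothesis of (4) we have $M\ls1$, so (4) is \eqref{persist}.

For (3), the contribution of $h$ is bounded by \eqref{hfinal}, because $\jb t^r\ls\lam^{-r}\om^{1/2}$. Now let $s>0$ and let $P\ge1$ be dyadic. By \eqref{g2}, the $L^2_tH^{1/2}$ norm of $\jb t^s\om\rho[g]$ over the set $\jb t\approx P$ is at most a constant times
\[
\sum_NN^sc_N\min\{(P/N)^s,(N/P)^{1-s}\}.
\]
By Young's inequality this has $\ell^2_P$ norm $\ls\|\fin\|_{(s)}$. This proves (3), with $\delta$ halved.

\emph{Part (1).} Let $e=\|f\|^2+2\|E\|_{L^2}^2$. As in Step 2 of the proof of Proposition~\ref{p.lin},
\[
\tfrac12\dot e+\nu\jb{Lf,f}=\jb{(E\cdot v)f,f}+\nu\jb{\Gamma(f,f),f}.
\]
By \eqref{coer}, \eqref{Pi}, \eqref{Gam} and \eqref{fsmall},
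\[
\dot e+c\nu\|\bv^{-1/2}f\|^2\ls\mathsf a^2\big(\nu\om^{-2}+\|E\|_{L^\infty}\big).
\]
Splitting at $\bv=(\nu t)^{1/3}$ gives
\[
e\ls(\nu t)^{1/3}\|\bv^{-1/2}f\|^2+e^{-p(\nu t)^{2/3}}\mathsf a^2 .
\]
Let $\Omega=e^{2\delta'(\nu t)^{2/3}}$, with $\delta'$ so small that $\Omega\ls\om^{1/2}$ and $4\delta'\le p$. After decreasing $\delta'$ further,
\[
\frac d{dt}(\Omega e)\ls\mathsf a^2\Big(\nu(\nu t)^{-1/3}e^{-\frac p2(\nu t)^{2/3}}+\nu\om^{-1}+\om^{1/2}\|E\|_{L^\infty}\Big).
\]
By \eqref{fields}, the bracket has a bounded integral over $[0,\infty)$. This proves (1). We take the smallest of the constants $\delta$ that have appeared.
\end{proof}

\section{Optimality of the threshold}\label{s.sharp}

\begin{proof}[Proof of Theorem~\ref{t.sharp}]
\emph{The data.} Choose $\beta,\gamma\in C_c^\infty(\R)$, with $\beta$ even and $\gamma$ odd, such that
\[
\int\beta=\int\xi^2\beta=0,\qquad\int\frac{\xi\beta'(\xi)}{1+\xi^2}d\xi=\int\frac{\xi\gamma(\xi)}{1+\xi^2}d\xi=1 .
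\]
This is possible because $1$, $\xi^2$ and $(\xi/(1+\xi^2))'$ are linearly independent. Choose also $\chi\in C_c^\infty(\R^2)$ with $\int\chi=1$. Let $w=K_1\lam$, with $K_1$ large, and let $0<a\le w$. Set
\[
\sqrt\mu\,\fin=\big[\varkappa w\beta(v_1/w)+a\gamma(v_1/w)\cos x_1\big]\chi(v_2,v_3),\qquad\varkappa=1+2\int\frac{v_1^2\mu}{v_1^2+w^2}dv .
\]
Then $E[\fin]=0$ and \eqref{cons} holds. For small $\nu$ we have $\mu+\sqrt\mu\fin>0$ and
\[
\|\fin\|_{(s)}\ls w^{3/2-s}\le K_1^{3/2}\nu^{\frac12-\frac s3},\qquad\|\fin\|_*\ls w^{3/2},\qquad\|(\fin)_{\neq}\|_*\ls aw^{1/2}.
\]
Suppose that a solution satisfies \eqref{fail}. We take $\nu$ so small that $Aw^{3/2}\le1$. Below, $O(a^2)$ denotes a quantity whose constant may depend on $A$, $K_1$ and $\nu$, but not on $a$.

\emph{An unstable coordinate.} Let $\psi=(v_1-iw)^{-1}$, let $e_1=(1,0,0)$, and let $F=\mu+\sqrt\mu f$. Define
\[
y(t)=\int\psi F_{e_1}\,dv,\qquad d(t)=1-\int\psi\,\rd_{v_1}F_0\,dv=1+\int\psi'F_0\,dv ,
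\]
where $F_0$ is the $x$-average of $F$. By construction $y(0)=a/2$ and $d(0)=0$. We have $E_{e_1}=-ie_1\rho[f]_{e_1}$ and $v_1\psi=1+iw\psi$. So testing \eqref{VPL} with $\psi$ gives
\begin{equation}\label{ode}
\dot y-wy=-i\,d\,\rho[f]_{e_1}+\nu\int\psi\,Q(F,F)_{e_1}dv+O(a^2).
\end{equation}
Here $O(a^2)$ accounts for $E\cdot\nab_vF_{\neq}$, which we bound by \eqref{fail} after an integration by parts.

For any test function $\varphi$,
\[
\int Q(G,G')\varphi\,dv=\int G'\big[(\Phi*G):\nab_v^2\varphi+2(\Phi*\nab_vG)\cdot\nab_v\varphi\big]dv .
\]
For $G=\sqrt\mu\,u$ we have $\|\Phi*G\|_{L^\infty}+\|\Phi*\nab_vG\|_{L^6}\ls|u|_2$. Also $|\sqrt\mu\,\psi^{(n)}|_2\ls w^{-n-1/2}$ and $\|\sqrt\mu\,\psi^{(n)}\|_{L^3}\ls w^{-n-2/3}$. Therefore
\[
\Big|\int Q(\sqrt\mu\,u,\sqrt\mu\,u')\psi^{(n)}dv\Big|\ls w^{-n-5/2}|u|_2|u'|_2\qquad(n=0,1).
\]
Recall that $Q(\mu,\mu)=0$ and $\nu=K_1^{-3}w^3$. Using \eqref{fail}, we find
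\[
\nu\Big|\int\psi\,Q(F,F)_{e_1}dv\Big|\ls AK_1^{-3}wa+O(a^2),\qquad|\dot d|\ls AK_1^{-3}w+O(a^2).
\]
Moreover $\|\rho[f]_{e_1}\|_{L^2_T}\ls Aaw^{1/2}$ and $|y(T)|\ls Aa$.

Multiply \eqref{ode} by $e^{-wt}$ and integrate over $[0,T]$, where $wT=K_1$. Since $\|wte^{-wt}\|_{L^2_t}\ls w^{-1/2}$, we obtain
\[
\frac a2\le C\big(Ae^{-K_1}+A^2K_1^{-3}\big)a+O(a^2).
\]
This is false if $K_1$ is large in terms of $A$, and $a$ is then chosen small.
\end{proof}

\appendix
\section{Local existence}

\begin{lemma}\label{l.loc}
There exist $\ep_*,c>0$, depending only on $q$, such that the following holds for $0<\nu\le1$. Suppose that $e^{p\bv^2}\fin\in H^2$ for all $p<q$, and that $\|e^{q\bv^2/16}\fin\|_{H^2}\le\ep_*$. Then \eqref{eq.f} has a unique solution on $[0,c\nu]$.
\end{lemma}

\begin{proof}
Starting from $f^0=0$, let $f^{n+1}$ solve the linear problem
\[
(\rd_t+v\cdot\nab_x+E[f^n]\cdot D+\nu L)f^{n+1}-\nu\Gamma(f^n,f^{n+1})=2E[f^n]\cdot v\sqrt\mu,\qquad f^{n+1}(0)=\fin .
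\]
While $\|f^n\|_{H^2}$ is small, Lemma~\ref{l.coll} shows that the collision terms are coercive up to lower order terms. The problem is then solved in the usual way, by adding a vanishing viscosity in $x$ and using the following estimate.

For $p\in[q/32,q)$ let $W_m=\bv^{4-2m}e^{p\bv^2-t\bv}$. Test the equation for $\rd_x^\alpha f^{n+1}$ with $W_{|\alpha|}^2\rd_x^\alpha f^{n+1}$, for $|\alpha|\le2$. The decreasing weight absorbs the drift, because $8\|E[f^n]\|_{L^\infty}\le1$. The term with $\Gamma$ is absorbed by \eqref{Gam}, which requires no weight on $f^n$. The commutators are bounded by using $\|E[f^n]\|_{H^3}\ls\|f^n\|_{H^2}$ and $|W_{m+1}Du|_2\ls|W_mu|_\sigma$. They are absorbed by the dissipation, at the cost of a Gr\"onwall factor $e^{Ct/\nu}$. So for $T=c\nu$,
\[
\sum_{|\alpha|\le2}\Big(\|W_{|\alpha|}\rd_x^\alpha f^{n+1}\|_{L^\infty_TL^2}+\nu^{\frac12}\|W_{|\alpha|}\rd_x^\alpha f^{n+1}\|_{L^2_T\sigma}\Big)\le C\sum_{|\alpha|\le2}\|W_{|\alpha|}(0)\rd_x^\alpha\fin\|+\tfrac12\|f^n\|_{L^\infty_TH^2}.
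\]
With $p=q/32$ this propagates the smallness. With larger $p$ it gives the other weighted bounds.

Now let $u^n=f^n-f^{n-1}$. The equation for $u^{n+1}$ has the sources
\[
2E[u^n]\cdot v\sqrt\mu-E[u^n]\cdot Df^n+\nu\Gamma(u^n,f^n).
\]
We apply the same energy estimate with no derivatives, with the weight $W_2$ and $p=q/32$. The sources contribute at most $C(T+\ep_*)\|u^n\|_{L^\infty_TL^2}$. So the iteration is a contraction in this norm, and its limit inherits the bounds above. Continuity in time follows from the energy identity. Applied to two solutions on short time intervals, the difference estimate gives uniqueness.
\end{proof}

\end{document}
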